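\documentclass[10pt, leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\swapnumbers
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Haus}{\mathscr{H}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\Clos}{Clos}
\DeclareMathOperator{\trace}{trace}

\title{Uniqueness of singular and of degenerate elliptic\\ Weingarten hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Alexandrov's sphere theorem for compact hypersurfaces that are locally graphs of merely continuous functions and satisfy a relation $F(\kappa_1,\dots,\kappa_n)=0$ in the viscosity sense. The function $F$ is strictly increasing and satisfies a mild balancing condition; neither concavity nor uniform ellipticity is assumed. The result covers constant $k$-th mean curvature, curvature quotients, all uniformly elliptic relations, and all elliptic relations for surfaces. For smooth hypersurfaces and symmetric $F$ we show that Alexandrov's ellipticity hypothesis can be replaced by strict monotonicity. We deduce characterizations of the ball among $W^{2,n}$-domains and among arbitrary convex bodies.
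\end{abstract}

\section{Introduction}

\subsection*{Background}

Alexandrov \cite{A58} proved that a compact connected embedded $\mathcal C^2$-hypersurface of $\R^{n+1}$ is a round sphere if its principal curvatures $\kappa_1\le\dots\le\kappa_n$ satisfy
\begin{equation}\label{W}
F(\kappa_1,\dots,\kappa_n)=0
\end{equation}
for a $\mathcal C^1$ function $F$ which is \emph{elliptic}, that is, has positive partial derivatives. The main example is the equation $\sigma_k(\kappa)=c$ of constant $k$-th mean curvature \cite{Ros,Kor}.

A long series of works asks how much smoothness this rigidity really needs. Schneider \cite{Sch} treated convex bodies by means of curvature measures, and Delgadino and Maggi \cite{DM} treated sets of finite perimeter when $k=1$. Santilli \cite{San} proved a Heintze--Karcher inequality for closed sets, and used it to characterize the ball among convex bodies by a lower bound on the pointwise $k$-th mean curvature. This approach was carried to sets of positive reach in \cite{HS} and to $W^{2,n}$-domains in \cite{SV}. All these results rest on integral formulas and are therefore tied to the elementary symmetric functions.

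For a general relation \eqref{W} the only available tool has been the method of moving planes. Alexandrov \cite{A62} extended it to hypersurfaces of class $\mathcal C^1\cap W^{2,n}$ under a \emph{uniform} ellipticity condition. Santilli and Valentini \cite[1.1]{SV} ask whether the $\mathcal C^1$ regularity and the uniform ellipticity are necessary, and they show that they are not for $\sigma_k=c$. The obstacle is that moving planes need the strong comparison principle and Hopf's lemma. For non-uniformly elliptic equations these are proved in \cite{CLN,LNW} when one of the two competitors is of class $\mathcal C^{1,1}$. A singular hypersurface and its mirror image are, however, equally singular, and for $k\ge3$ the $k$-th mean curvature equation does have local viscosity solutions which are not $\mathcal C^{1,1}$ \cite{Urb}. The classical argument also breaks down for smooth hypersurfaces once a partial derivative of $F$ is allowed to vanish.

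\subsection*{Results of the present paper}

We give a proof of the sphere theorem that overcomes both difficulties. Throughout, $n\ge2$ and balls have positive curvature.

\begin{Definition}\label{def}
A \emph{curvature function} is a function $F\in\mathcal C^1(\R^n)$ which is strictly increasing in each variable and satisfies $\nabla F\neq0$ on $\{F=0\}$. We put
\[
W=\{\kappa:\kappa_1\le\dots\le\kappa_n,\ F(\kappa)=0\},\qquad
a_i=\frac{\partial_iF}{\partial_1F+\dots+\partial_nF}\quad\text{on }W.
\]
We call $F$ \emph{balanced} if for every $t>0$ there is $\eta>0$ such that
\begin{equation}\label{E}
a_j(\kappa)+\sum_{i=1}^na_i(\kappa)(\kappa_i-t)^2\ge\eta\qquad\text{whenever $\kappa\in W$ and $|\kappa_j-t|\le\eta$.}
\end{equation}
\end{Definition}

Condition \eqref{E} matters only where the weights $a_i$ concentrate on curvatures close to a single positive number $t$. There it asks that no curvature close to $t$ be left without weight. If $F$ is elliptic or symmetric, it holds automatically on bounded subsets of $W$. We verify it in \ref{examples} for:
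\begin{itemize}
\item the relations $\sigma_k=\sum_{l<k}c_l\sigma_l$ in the G\aa rding cone $\Gamma_k$, with $c_l\ge0$ not all zero, in particular $\sigma_k=c$ and $\sigma_k/\sigma_l=c$;
\item the concave relations of Caffarelli, Nirenberg and Spruck \cite{CNS};
\item all uniformly elliptic relations and, if $n=2$, all elliptic relations;
\item sums such as $\sum\arctan\kappa_i=c$, or $\sum\kappa_i^m=c>0$ with $m$ odd.
\end{itemize}

An open set has \emph{continuous boundary} if near each boundary point it is the subgraph, in some direction, of a continuous function. Viscosity solutions are recalled in \ref{viscosity}. Our main result is the following.

\begin{Theorem}\label{main intro}
Suppose $F$ is a balanced curvature function and $\Omega\subseteq\R^{n+1}$ is a bounded open set with continuous boundary which is a viscosity solution of \eqref{W}.

Then $\Omega$ is a finite union of open balls with equal radii and disjoint closures.
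\end{Theorem}

The boundary is not assumed to be rectifiable, or even to have zero Lebesgue measure. The same proof improves the classical theorem.

\begin{Theorem}\label{smooth intro}
Suppose $F$ is a symmetric curvature function and $\Sigma\subseteq\R^{n+1}$ is a compact connected embedded $\mathcal C^{1,1}$-hypersurface satisfying \eqref{W} almost everywhere.

Then $\Sigma$ is a round sphere.
\end{Theorem}

For instance, a compact connected embedded $\mathcal C^2$-hypersurface on which $\kappa_1^3+\dots+\kappa_n^3$ is constant is a sphere, although this equation loses ellipticity wherever a principal curvature vanishes. We have not found Theorem \ref{smooth intro} in the literature, even for smooth surfaces in $\R^3$.

Section \ref{applications} contains three applications to an arbitrary balanced $F$. Theorem \ref{sobolev} is the sphere theorem for $W^{2,n}$-domains, which answers the question of \cite{SV} for this class. Theorem \ref{convex} characterizes the ball among all convex bodies through the pointwise and generalized curvatures used in \cite{San}. Theorem \ref{compactness} identifies limits of almost Weingarten hypersurfaces without curvature bounds.

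The proof studies the single function
\begin{equation}\label{Q}
Q(x,y)=\frac{|x|^2-|y|^2}{2|x-y|},\qquad x\in\Clos\Omega,\quad y\notin\Omega,\quad x\ne y,
\end{equation}
which is the signed distance of the bisector of $x$ and $y$ from the origin. Maximizing $Q$ amounts to moving the planes in all directions at once. Since the direction is now a variable, the second order condition at a maximum says more than that the curvatures at $x$ and $y$ are ordered. They are separated by a multiple of $(M-tI)^2$, where $M$ is an intermediate second fundamental form and $t$ is the curvature of the sphere tangent at both points. This extra term forces contact to occur at an umbilical value of the curvatures, where the equation is uniformly elliptic.

Reflection in all hyperplanes that miss a ball was used to obtain gradient bounds in \cite{CG,FK}. Doubling the variables with a concave modulus is the technique of Ishii and Lions \cite{IL}; see \cite{And} for two-point maximum principles in geometry. A different moving plane method, for singular varifolds, is developed in \cite{HHW}.

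\paragraph{Additional note.} Neither the strict monotonicity of $F$ nor the continuity of the boundary can be omitted; see \ref{tubes} and \ref{lenses}. We do not know whether \eqref{E} can be omitted from Theorem \ref{main intro} for elliptic $F$ when $n\ge3$. The theorems of \cite{Sch,DM,HS} use other notions of weak solution, and we do not claim to recover them.

\section{Preliminaries}

\subsection*{Notation and basic concepts}

We write $\sim$ for the difference of sets and $\bullet$ for the inner product. Symmetric matrices are identified with quadratic forms, with $S[\xi]=S\xi\bullet\xi$ and $S\bullet S'=\trace(SS')$. A curvature function $F$ is fixed. For a symmetric form $S$ on an $n$-dimensional Euclidean space, $F(S)$ is the value of $F$ at the increasingly ordered eigenvalues of $S$. It is continuous in $S$, and the min-max principle gives
\begin{equation}\label{mono}
F(S)<F(S')\qquad\text{if $S\le S'$ and $S\ne S'$.}
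\end{equation}
In particular $F(tI)=0$ for at most one $t$. If $\varphi$ is of class $\mathcal C^2$ and $\nabla\varphi(x)\ne0$, then $\II_\varphi(x)$ is the restriction of $D^2\varphi(x)/|\nabla\varphi(x)|$ to $\nabla\varphi(x)^\perp$. All test functions below are of class $\mathcal C^2$ and have nonzero gradient at the point considered.

\subsection*{Viscosity solutions}

\begin{Definition}\label{viscosity}
A closed set $A\subseteq\R^{n+1}$ satisfies the \emph{outer inequality} if $F(\II_\varphi(x))\le0$ whenever $\varphi|A$ has a local maximum at $x$. A closed set $B$ satisfies the \emph{inner inequality} if $F(\II_\varphi(y))\ge0$ whenever $\varphi|B$ has a local minimum at $y$. An open set $\Omega$ is a \emph{viscosity solution} of \eqref{W} if $\Clos\Omega$ satisfies the outer inequality and $\R^{n+1}\sim\Omega$ satisfies the inner inequality.
\end{Definition}

If the boundary is continuous, it suffices to test with graphs, by the next lemma. Hence \ref{viscosity} says precisely that the functions representing $\partial\Omega$ are viscosity solutions in the usual sense of \cite{CIL}.

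\begin{Lemma}\label{graphs}
Suppose that near $z\in\partial\Omega$ we have $\Omega=\{x:x\bullet v<u(x')\}$, where $|v|=1$, $x'$ is the projection of $x$ onto $v^\perp$, and $u$ is continuous. Suppose $\varphi|\Clos\Omega$ has a local maximum at $z$.

Then there are points $z_j\to z$ and test functions $\varphi_j$ such that $\varphi_j|\Clos\Omega$ has a local maximum at $z_j$, $\nabla\varphi_j(z_j)\bullet v>0$, and the eigenvalues of $\II_{\varphi_j}(z_j)$ converge to those of $\II_\varphi(z)$. The same holds for local minima on $\R^{n+1}\sim\Omega$.
\end{Lemma}

\begin{proof}
Subtracting $|x-z|^4$, we make the maximum strict. Put $\tau(x)=x\bullet v-u(x')$ and let $x_j$ maximize $\varphi-j^{-1}\exp(j\tau)$ on a small closed ball centred at $z$. The maximum is at least $\varphi(z)-1/j$, so every limit point of $x_j$ satisfies $\tau\le0$ and $\varphi\ge\varphi(z)$. Thus $x_j\to z$. Differentiating in the direction $v$ gives $\nabla\varphi(x_j)\bullet v>0$. Moreover $\varphi\le\varphi(x_j)$ at the points of the ball where $\tau\le\tau(x_j)$. We take $z_j=x_j-\tau(x_j)v$ and $\varphi_j=\varphi(\cdot+\tau(x_j)v)$. For minima, replace $\varphi,v$ by $-\varphi,-v$.
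\end{proof}

We use the Crandall--Ishii lemma in the following form.

\begin{Lemma}\label{sums}
Suppose $A$ satisfies the outer inequality, $B$ satisfies the inner inequality, $\Phi$ is of class $\mathcal C^2$ near $(x,y)$, and $\Phi|A\times B$ has a local maximum at $(x,y)$. Suppose $N_1=\nabla_x\Phi(x,y)$ and $N_0=-\nabla_y\Phi(x,y)$ are nonzero, and $\varepsilon>0$.

Then there are symmetric forms $X$ on $N_1^\perp$ and $Y$ on $N_0^\perp$ with $F(X)<0\le F(Y)$ and
\[
|N_1|\,X[\xi]-|N_0|\,Y[\zeta]\ge D^2\Phi(x,y)[(\xi,\zeta)]-\varepsilon(|\xi|^2+|\zeta|^2)
\]
for $\xi\in N_1^\perp$, $\zeta\in N_0^\perp$. If $A=\Clos\Omega$ and $B=\R^{n+1}\sim\Omega$ for a bounded $\mathcal C^{1,1}$-domain $\Omega$, then also $X\le\Lambda I$ and $Y\ge-\Lambda I$, with $\Lambda$ depending only on $\Omega$.
\end{Lemma}

\begin{proof}
We apply \cite[Theorem 3.2]{CIL}, which is stated for arbitrary locally compact sets, to the zero functions on $A$ and $B$ and to the test function $-\Phi$. It yields matrices with $\operatorname{diag}(X_1,X_2)\le-D^2\Phi(x,y)+\frac\varepsilon2I$ such that $(-N_1,X_1)$ and $(N_0,X_2)$ are limits of superjets of these zero functions. Here $(q,S)$ is a superjet at $z$ if $q\bullet(w-z)+\frac12S[w-z]\ge o(|w-z|^2)$ for $w$ in the set. By \ref{viscosity} and the continuity of $F$, the restrictions to $N_1^\perp$ and $N_0^\perp$ satisfy $F(-X_1/|N_1|)\le0\le F(X_2/|N_0|)$. We take for $X$ and $Y$ the restrictions of $-(X_1+\frac\varepsilon2I)/|N_1|$ and $X_2/|N_0|$. The last assertion follows by restricting the superjets to interior and exterior tangent balls of radius $1/\Lambda$.
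\end{proof}

\subsection*{Balanced curvature functions}

\begin{Remark}\label{canonical}
Relations defined only on a cone fit into \ref{def}. Let $\Gamma$ be an open convex cone containing the positive cone, and let $\Psi\in\mathcal C^1(\Gamma)$ have positive partial derivatives. Suppose $D=\{\Psi\ge c\}$ is a nonempty closed proper subset of $\R^n$. By the implicit function theorem,
\[
F(\kappa)=\max\{\tau:\kappa-(\tau,\dots,\tau)\in D\}
\]
is an elliptic curvature function, with $\{F\ge0\}=D$ and $\{F=0\}=\{\Psi=c\}$. On the latter set $\nabla F$ is proportional to $\nabla\Psi$.

This applies to $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$, $c=-1$ and
\begin{equation}\label{quot}
\Psi=-\sum_{l=0}^{k-1}c_l\frac{\sigma_l}{\sigma_k}=-\sum_{l=0}^{k-1}\frac{c_l}{q_{l+1}\cdots q_k},\qquad q_m=\frac{\sigma_m}{\sigma_{m-1}},
\end{equation}
where the $c_l\ge0$ are not all zero. Indeed, let $\sigma_{m;i}$ be the value of $\sigma_m$ with $\kappa_i$ replaced by $0$. Newton's inequality gives, on $\Gamma_k$ and for $m\le k$,
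\begin{equation}\label{newton}
\partial_iq_m=\frac{\sigma_{m-1;i}^2-\sigma_{m;i}\,\sigma_{m-2;i}}{\sigma_{m-1}^2}\ge\frac1m\Big(\frac{\sigma_{m-1;i}}{\sigma_{m-1}}\Big)^2>0 .
\end{equation}
It also gives $q_1\ge\dots\ge q_k$. So on bounded subsets of $D$ all the $q_m$ are bounded above and away from zero, and $D$ is closed.
\end{Remark}

\begin{Lemma}\label{examples}
If $F$ is elliptic or symmetric, then \eqref{E} holds on every bounded subset of $W$, with $\eta$ depending on the subset. Moreover, a curvature function $F$ is balanced in each of the following cases:
\begin{enumerate}
\item $\inf_Wa_j>0$ for every $j$;
\item $n=2$ and $F$ is elliptic or symmetric;
\item $F=\sum_i\phi(\kappa_i)-c$ with $\phi'>0$ on $(0,\infty)$;
\item $F$ is symmetric, $\{F\ge0\}$ is convex, and for every $t>0$ there is $R$ with $F(t,\dots,t,R)\ge0$;
\item $F$ is obtained from \eqref{quot} as in \ref{canonical}.
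\end{enumerate}
\end{Lemma}

\begin{proof}
If \eqref{E} fails, there are $t>0$, an index $j$ and a sequence in $W$ along which
\[
\kappa_j\to t,\qquad a_j\to0,\qquad \textstyle\sum_ia_i(\kappa_i-t)^2\to0 .
\]
Passing to a subsequence, we find $i\ne j$ with $a_i\ge1/n$, and then $\kappa_i\to t$. This excludes cases 1 and 3. If the sequence is bounded, a limit point has $\kappa_i=\kappa_j$ and $a_j=0<a_i$, which is impossible for elliptic or symmetric $F$. This proves the first assertion and case 2.

In cases 4 and 5 the sum $\sigma_1$ is bounded below on $W$; in case 4 one sees this by averaging over permutations. So we may assume $\kappa_n\to\infty$, and then
\begin{equation}\label{conc}
\textstyle\sum_ia_i\kappa_i\to t,\qquad a_n\kappa_n^2\to0 .
\end{equation}
In case 4 choose $\mu=(t/2,\dots,t/2,R)\in\{F\ge0\}$. Convexity gives $\sum_ia_i(\mu_i-\kappa_i)\ge0$, but this sum tends to $-t/2$.

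In case 5 we have $a_i=\sum_mb_m\partial_iq_m$ with $b_m\ge0$. We use $\sum_i\sigma_{m-1;i}=(n-m+1)\sigma_{m-1}$ and the standard inequality $\kappa_n\sigma_{m-1;n}\ge c(n)\sigma_m$, valid in $\Gamma_m$ when $\kappa_n$ is the largest entry (see \cite{CW}). With \eqref{newton} they give $\sum_i\partial_iq_m\ge c'$ and $\kappa_n^2\partial_nq_m\ge c'q_m^2$ for some $c'=c'(n)>0$. Since $q_m$ is homogeneous of degree one,
\[
\Big(\sum_ia_i\kappa_i\Big)^2=\Big(\sum_mb_mq_m\Big)^2\le\sum_mb_m\,\sum_mb_mq_m^2\le (c')^{-2}a_n\kappa_n^2 .
\]
This contradicts \eqref{conc}.
\end{proof}

\section{Interpolation of second fundamental forms}

The forms given by \ref{sums} may be arbitrarily large. We interpolate between them by sup-convolution, in the spirit of \cite{LL} and \cite[Appendix]{CIL}. All matrices in this section are symmetric $n\times n$ matrices.

\begin{Lemma}\label{supconv}
Suppose $P>0$ and $U[\xi]-V[\zeta]\ge-P[\xi-\zeta]$ for all $\xi,\zeta$.

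Then $V\le P$, and $Z_\tau=V(I-\tau P^{-1}V)^{-1}$ satisfies, for $0\le\tau\le\frac12$,
\[
\tfrac{d}{d\tau}Z_\tau=Z_\tau P^{-1}Z_\tau,\qquad V\le Z_\tau\le U,\qquad U[\xi]-Z_\tau[\zeta]\ge-2P[\xi-\zeta].
\]
Moreover $-2P\le Z_{1/2}\le2P$.
\end{Lemma}

\begin{proof}
After a linear change of variables, $P=I$. Taking $\xi=0$ shows that the eigenvalues $\mu$ of $V$ are at most $1$. Those of $Z_\tau$ are $\mu/(1-\tau\mu)$. This gives the differential equation, the inequality $V\le Z_\tau$ and the bounds on $Z_{1/2}$. For $\tau>0$ we have $Z_\tau[\zeta]=\max_\chi\big(V[\chi]-|\zeta-\chi|^2/\tau\big)$, and
\[
V[\chi]\le U[\xi]+|\xi-\chi|^2\le U[\xi]+\frac{|\xi-\zeta|^2}{1-\tau}+\frac{|\zeta-\chi|^2}{\tau}.
\]
The remaining assertions follow.
\end{proof}

\begin{Lemma}\label{path}
Suppose $r_0,r_1,\ell>0$, $F(X)<0\le F(Y)$, $r_0Y-S_0\le Z$ and
\[
(r_1X-S_1)[\xi]-Z[\zeta]\ge-\frac{|\xi-\zeta|^2}{2\ell}\qquad\text{for all }\xi,\zeta .
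\]
For $0\le\tau\le1$ let $r_\tau$ and $S_\tau$ be the affine interpolations, and put
\[
G_\tau=Z(I-\tau\ell Z)^{-1},\qquad M_\tau=(G_\tau+S_\tau)/r_\tau .
\]

Then $\ell Z\le\frac12I$, $r_0Y-S_0\le G_\tau\le r_1X-S_1$ and $F(M_1)<0\le F(M_0)$. Moreover, for some $\tau$ the matrix $M_\tau$ has eigenvalues $\kappa\in W$ and corresponding orthonormal eigenvectors $v_i$ such that $\ba=\sum_ia_i(\kappa)\,v_i\otimes v_i$ satisfies
\begin{equation}\label{key}
\ba\bullet\big(\ell G_\tau^2+S_1-S_0-(r_1-r_0)M_\tau\big)\le0 .
\end{equation}
\end{Lemma}

\begin{proof}
The first assertions follow from \ref{supconv} with $P=I/(2\ell)$ and from \eqref{mono}. Let $\tau<1$ be the largest parameter with $F(M_\tau)\ge0$, so that $F(M_\tau)=0$. The path of matrices is real analytic. By Rellich's theorem \cite[II.6]{Kato}, its eigenvalues and orthonormal eigenvectors $v_i$ can be chosen analytic near $\tau$. We label them so that the eigenvalues are ordered on a right neighbourhood of $\tau$. The right derivative of $F$ along the path is then $\sum_i\partial_iF(\kappa)\,M'_\tau[v_i]$, and it is nonpositive. Finally, $r_\tau M_\tau'$ is the matrix in parentheses in \eqref{key}.
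\end{proof}

\section{Closed sets}

For $x\ne y$ we write $s=|x-y|$ and $e=(x-y)/s$. The function \eqref{Q} is
\[
Q(x,y)=\tfrac12(x+y)\bullet e=x\bullet e-\tfrac s2 .
\]
We first examine its maxima away from the diagonal. No regularity of the sets is needed here.

\begin{Lemma}\label{off}
Suppose $A$ satisfies the outer inequality, $B$ satisfies the inner inequality, and $Q|A\times B$ has a local maximum $\rho>0$ at $(x_0,y_0)$, where $x_0\ne y_0$. Put
\[
p=\rho\,\frac{x_0-y_0}{|x_0-y_0|},\qquad r=|x_0-p|=|y_0-p|>0,\qquad\nu=\frac{x_0-p}r .
\]

Then $F(r^{-1}I)=0$.

Suppose in addition that $\beta$ is of class $\mathcal C^2$, $\beta(x_0)=0$, and $\beta(x)<0$ for all $(x,y)\in A\times B$ with $Q(x,y)=\rho$ that are close to, but different from, $(x_0,y_0)$. Then there is a symmetric form $\ba$ on $\nu^\perp$, with eigenvalues $a_i(r^{-1},\dots,r^{-1})$, such that
\begin{equation}\label{beta}
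\ba\bullet\big(D^2\beta(x_0)|\nu^\perp\big)\le r^{-1}\,\nabla\beta(x_0)\bullet\nu .
\end{equation}
\end{Lemma}

\begin{proof}
The function $\Phi_0=\frac12(|x|^2-|y|^2)-\rho s=s(Q-\rho)$ is nonpositive on a small compact neighbourhood of $(x_0,y_0)$ in $A\times B$. For $\delta>0$ let $(x,y)$ maximize $\Phi=\Phi_0+\delta\beta(x)$ on it. Then $-\delta\beta(x)\le\Phi_0(x,y)\le0$. Hence, as $\delta\to0$,
\[
(x,y)\to(x_0,y_0),\qquad\Phi_0(x,y)=o(\delta).
\]
To prove the first assertion we take instead $\beta=0$ and $(x,y)=(x_0,y_0)$ for every $\delta$.

The vectors in \ref{sums} are $N_1=x-\rho e+\delta\nabla\beta(x)$ and $N_0=y-\rho e$. Put $r_i=|N_i|$. Since $|x-\rho e|^2-|y-\rho e|^2=2\Phi_0$, we have
\begin{equation}\label{radii}
r_1-r_0=\delta\,\nabla\beta(x_0)\bullet\nu+o(\delta).
\end{equation}
The reflection $R_e=I-2e\otimes e$ maps $x-\rho e$ to $y-\rho e-2s^{-1}\Phi_0\,e$. So there is an orthogonal map $R=R_e+O(\delta)$ taking $N_1^\perp$ onto $N_0^\perp$, and we identify these spaces through $R$. If $\pi$ is the projection onto $e^\perp$, then
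\[
D^2\Phi[(\xi,R\zeta)]=|\xi|^2+\delta D^2\beta(x)[\xi]-|\zeta|^2-\frac\rho s|\pi(\xi-R\zeta)|^2 .
\]
As $\pi R_e=\pi$, the last term is at least $-L|\xi-\zeta|^2-L\delta^2|\zeta|^2$, with $L$ independent of $\delta$. Thus \ref{sums}, with $\varepsilon=\delta^2$, gives
\[
(r_1X-S_1)[\xi]-(r_0Y-S_0)[\zeta]\ge-L|\xi-\zeta|^2,
\]
where $S_0=I+O(\delta^2)$ and $S_1=I+\delta D^2\beta(x)|N_1^\perp+O(\delta^2)$.

By \ref{supconv} with $P=LI$, the matrix $Z=Z_{1/2}$ has norm at most $2L$ and satisfies the hypotheses of \ref{path} with $\ell=1/(4L)$. Along a subsequence $Z\to Z_*$. With $G_*=Z_*(I-\ell Z_*)^{-1}$ we obtain
\[
F\big(r^{-1}(I+G_*)\big)\le0\le F\big(r^{-1}(I+Z_*)\big).
\]
But $G_*-Z_*=\ell Z_*^2(I-\ell Z_*)^{-1}\ge0$. So \eqref{mono} forces $Z_*=0$ and $F(r^{-1}I)=0$. It follows that $M_\tau\to r^{-1}I$. To obtain \eqref{beta}, we drop the nonnegative first term of \eqref{key}, divide by $\delta$, use \eqref{radii}, and pass to a further subsequence.
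\end{proof}

The next statement contains Theorem \ref{main intro}.

\begin{Theorem}\label{main}
Suppose $\Omega\subseteq\R^{n+1}$ is a bounded open set with continuous boundary which is a viscosity solution of \eqref{W}. Suppose that either $F$ is balanced, or $F$ is symmetric and $\partial\Omega$ is of class $\mathcal C^{1,1}$.

Then $\Omega$ is a finite union of open balls with equal radii and disjoint closures.
\end{Theorem}

\begin{proof}
Each boundary point has a neighbourhood that meets $\Omega$ in a connected set. Hence $\Omega$ has finitely many components, their closures are disjoint, and each satisfies the hypotheses. By \eqref{mono} only one radius is possible. So we assume that $\Omega$ is nonempty and connected, and we put $A=\Clos\Omega$ and $B=\R^{n+1}\sim\Omega$.

We first choose the origin. Let $\rho_0$ be the supremum of $Q$ over pairs of distinct points $(x,y)\in A\times B$. Since $Q\le|x|-s/2$, it is finite and maximizing sequences are bounded. Since $Q$ is antisymmetric on $\partial\Omega\times\partial\Omega$, we have $\rho_0\ge0$. Take a maximizing sequence along which $e\to e_0$, and translate $\Omega$ by $e_0$. This adds $e_0\bullet e$ to $Q$. After the translation the supremum is $\rho=\rho_0+1>0$, and $e\to e_0$ along \emph{every} maximizing sequence.

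Put $p=\rho e_0$ and $\Pi=\{x:x\bullet e_0=\rho\}$, and let $x^*$ be the mirror image of $x$ in $\Pi$. Every convergent maximizing sequence tends to a pair $(x,x^*)$ with $x\bullet e_0\ge\rho$. Let $T$ be the set of all points $x$ obtained in this way. It is nonempty and compact.

\medskip
\textbf{Claim 1.} \emph{If $T\not\subseteq\Pi$, then $\Omega$ is a ball.}

For $x\in T\sim\Pi$, the pair $(x,x^*)$ maximizes $Q$. By \ref{off}, the set $T\sim\Pi$ lies in the open hemisphere
\[
H=\{x:|x-p|=r,\ x\bullet e_0>\rho\},
\]
where $r$ is the unique number with $F(r^{-1}I)=0$. Under either hypothesis the numbers $a_i(r^{-1},\dots,r^{-1})$ are positive.

Suppose $H\not\subseteq T$. As $H$ is connected, there is $z\in H\sim T$ which is closer to $T$ than to $\Pi$. A point $x_0$ of $T$ nearest to $z$ then lies in $H$. For $\lambda>0$ put
\[
g(x)=\tfrac12\big(|x-z|^2-|x_0-z|^2\big),\qquad\beta(x)=-g(x)+\lambda g(x)^2-|x-x_0|^2 .
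\]
Since $g\ge0$ on $T$, the function $\beta$ is admissible in \ref{off}. We have
\[
\nabla\beta(x_0)=z-x_0,\qquad D^2\beta(x_0)=-3I+2\lambda(x_0-z)\otimes(x_0-z).
\]
The vector $x_0-z$ is not parallel to $x_0-p$, so \eqref{beta} fails for large $\lambda$. Therefore $H\subseteq T$.

For $x\in H$ both partial gradients of $Q$ at $(x,x^*)$ are nonzero. Hence $x$ is not interior to $A$ and $x^*$ is not interior to $B$. It follows that the whole sphere $\{|x-p|=r\}$ lies in $\partial\Omega$. A point $y$ inside this sphere lies strictly between $x$ and $x^*$ for some $x\in H$. Then $Q(x,y)>\rho$, so $y\in\Omega$. As $\Omega$ is connected, Claim 1 follows.

\medskip
\textbf{Claim 2.} \emph{If $T\subseteq\Pi$, then $T=\{p\}$.}

Suppose $x_0\in T\sim\{p\}$. Put $f(x)=|x|^2/2$ and fix $m$ with $f(p)<m<f(x_0)$. For $0<\delta<1$ define
\[
f_\delta=f+\tfrac\delta2(f-m)^2,\qquad\psi(x,y)=\tfrac12\big(f(x)+f(y)\big)-m,
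\]
\[
\Theta(x,y)=\frac{f_\delta(x)-f_\delta(y)}s-\rho+\delta s=Q-\rho+\delta(Q\psi+s).
\]
Let $\epsilon$ be the supremum of $\sqrt s\,\Theta$ over the pairs in $A\times B$ with $0<s\le1$. Along a maximizing sequence for $Q$ that tends to $(x_0,x_0)$, the limit of $\Theta$ is positive. So $\epsilon>0$. Since $\Theta$ is bounded, the supremum is attained at a pair $(x,y)$ with $s>0$. From now on $s,e,Q,\psi$ refer to this pair, and $\theta=\Theta(x,y)=\epsilon/\sqrt s$. The symbols $O$ and $o$ refer to $\delta\to0$, with constants independent of $\delta$.

From $\theta>0$ and $Q\le\rho$ we get $\theta=O(\delta)$, $Q\to\rho$ and $Q\psi+s>0$. Since $T\subseteq\Pi$, along a subsequence
\[
x,y\to x_*\in T,\qquad s\to0,\qquad e\to e_0,\qquad f(x_*)\ge m .
\]
In particular $r=|x_*-p|>0$. We shall contradict \eqref{E} with $t=1/r$.

Let $\omega(\sigma)=\rho\sigma-\delta\sigma^2+\epsilon\sqrt\sigma$. The function
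\[
\Phi(\tilde x,\tilde y)=f_\delta(\tilde x)-f_\delta(\tilde y)-\omega(|\tilde x-\tilde y|)
\]
has a local maximum on $A\times B$ at $(x,y)$. We have
\[
\omega'(s)=\rho-2\delta s+\frac\theta2,\qquad\gamma:=-\omega''(s)=2\delta+\frac\theta{4s},\qquad\gamma s=O(\delta).
\]
The vectors in \ref{sums} are
\[
N_1=\alpha_1x-\omega'(s)e,\qquad N_0=\alpha_0y-\omega'(s)e,
\]
where $\alpha_1=1+\delta\psi+\delta Qs/2$ and $\alpha_0=1+\delta\psi-\delta Qs/2$. Both converge to $x_*-p$. Using $Q(1+\delta\psi)=\theta+\rho-\delta s$, we compute
\[
N_1-N_0=se+O(\delta s),\qquad (N_1+N_0)\bullet e=\theta+2\delta s+\tfrac12\delta Qs^2=O(\gamma s).
\]
Therefore the numbers $r_i=|N_i|$ satisfy
\begin{equation}\label{r}
r_i\to r,\qquad r_1-r_0=O(\delta s).
\end{equation}

Write $x=(Q+s/2)e+bu$ and $y=(Q-s/2)e+bu$, where $u\perp e$ is a unit vector and $b\to r$. Let $E=\{e,u\}^\perp$ and
\[
w_i=r_i^{-1}\big((N_i\bullet u)e-(N_i\bullet e)u\big).
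\]
Then $N_i^\perp=\R w_i\oplus E$, and the preceding estimates give
\[
w_i\bullet e\to1,\qquad w_1-w_0=O(s),\qquad(w_1+w_0)\bullet u=O(\gamma s).
\]
We identify $\R\times E$ isometrically with $N_1^\perp$ and with $N_0^\perp$ by
\[
\xi=(\xi_1,\xi')\mapsto\xi_1w_1+\xi',\qquad\zeta=(\zeta_1,\zeta')\mapsto-\zeta_1w_0+\zeta' .
\]
The difference $z$ of the two images has component $\xi'-\zeta'$ in $E$, and
\begin{align*}
z\bullet e&=(1+o(1))(\xi_1+\zeta_1)+O(s)(\xi_1-\zeta_1),\\
z\bullet u&=O(\gamma s)(\xi_1+\zeta_1)+O(s)(\xi_1-\zeta_1).
\end{align*}
Hence the contribution of $\omega$ to $D^2\Phi$ is
\begin{multline*}
\gamma(z\bullet e)^2-\frac{\omega'(s)}s\big((z\bullet u)^2+|\xi'-\zeta'|^2\big)\\
\ge\Big(\frac\gamma3-O(\gamma^2s)\Big)(\xi_1+\zeta_1)^2-O(s)(\xi_1-\zeta_1)^2-O(s^{-1})|\xi'-\zeta'|^2 .
\end{multline*}
Put $h=\min\{\delta,s\}$. For small $\delta$ the first coefficient is at least $\gamma/4\ge h/2$. Also $(\xi_1+\zeta_1)^2\ge2\xi_1^2-(\xi_1-\zeta_1)^2$. So the last expression is at least
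\[
h\xi_1^2-P[\xi-\zeta],\qquad\text{where}\quad P[\xi]=L\big(s\,\xi_1^2+s^{-1}|\xi'|^2\big)
\]
and $L$ is independent of $\delta$. The Hessians of $f_\delta$ at $x$ and at $y$ become
\[
\alpha_1|\xi|^2+\delta(x\bullet w_1)^2\xi_1^2\qquad\text{and}\qquad\alpha_0|\zeta|^2+\delta(y\bullet w_0)^2\zeta_1^2,
\]
and these two forms differ by $O(\delta s)$. Let $d=(1,0)\in\R\times E$. Lemma \ref{sums}, with $\varepsilon=\delta s$, now yields
\[
(r_1X-S_1)[\xi]-(r_0Y-S_0)[\zeta]\ge-P[\xi-\zeta],
\]
where
\begin{equation}\label{S}
S_0=I+O(\delta),\qquad S_1-S_0=h\,d\otimes d+O(\delta s).
\end{equation}

Next we choose an intermediate matrix that almost annihilates a vector close to $d$. Let $Z_\tau$ be the path given by \ref{supconv}. Since $P^{-1}\ge(Ls)^{-1}d\otimes d$,
\[
\frac d{d\tau}\trace\arctan Z_\tau=P^{-1}\bullet Z_\tau^2(I+Z_\tau^2)^{-1}\ge\frac1{Ls}\,\big(Z_\tau^2(I+Z_\tau^2)^{-1}\big)[d].
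\]
By the mean value theorem, the left side is at most $2n\pi$ for some $\tau\in(0,\frac12)$. Let $Z$ be the corresponding matrix. Let $d'$ be the projection of $d$ onto the sum of the eigenspaces of $Z$ with eigenvalues in $[-1,1]$. Then
\begin{equation}\label{kernel}
|d-d'|^2+|Zd'|^2\le4n\pi Ls\to0 .
\end{equation}

As $2P\le2Ls^{-1}I$, Lemma \ref{path} applies to $Z$ with $\ell=s/(4L)$. Let $G$, $M$, $\kappa$, $v_i$, $\ba$ be the objects in \eqref{key}, and let $\tau$ now denote the parameter there. By \eqref{r} and \eqref{S},
\begin{equation}\label{M}
M-tI=r_\tau^{-1}G+o(1).
\end{equation}
Put $J=\ba\bullet G^2=\sum_ia_i|Gv_i|^2$. Then $|\ba\bullet M|=O(1+J)$, and \eqref{key} becomes
\[
\frac s{4L}\,J+h\,\ba[d]\le O(\delta s)(1+J).
\]
It follows that $J=O(\delta)$, and then that $\ba[d]=O(\max\{\delta,s\})\to0$. By \eqref{M},
\[
\sum_ia_i(\kappa_i-t)^2=\sum_ia_i|(M-tI)v_i|^2\to0 .
\]
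Choose $j$ with $(v_j\bullet d)^2\ge1/n$. Then $a_j\le n\,\ba[d]\to0$. Since $\ell Z\le\frac12I$, we have $|Gd'|\le2|Zd'|$. So \eqref{kernel} and \eqref{M} give
\[
|\kappa_j-t|\,|v_j\bullet d'|\le|(M-tI)d'|\to0,
\]
and hence $\kappa_j\to t$. If $F$ is balanced, this contradicts \eqref{E}.

If $\partial\Omega$ is of class $\mathcal C^{1,1}$, then $r_0Y-S_0\le G\le r_1X-S_1$ and the last assertion of \ref{sums} show that $\kappa$ stays bounded. For symmetric $F$ this contradicts the first assertion of \ref{examples}. Claim 2 is proved.

\medskip
\textbf{Claim 3.} \emph{$T\ne\{p\}$.}

Suppose $T=\{p\}$. Then every maximizing sequence tends to $(p,p)$, and $p\in A\cap B=\partial\Omega$. Since the boundary is continuous, there are a unit vector $v$ and a compact neighbourhood $A'$ of $p$ in $A$ such that $A'-\delta v\subseteq\Omega$ for all small $\delta>0$. So $Q$ attains its maximum $\rho_\delta$ on $(A'-\delta v)\times B$ at a pair of distinct points $(x_\delta,y_\delta)$, with direction $e_\delta$.

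Clearly $\rho_\delta\le\rho$. Translating the first point of an almost maximizing pair shows that $\rho_\delta\to\rho$. Thus $(x_\delta,y_\delta)$ is a maximizing sequence in $A\times B$, whence $x_\delta,y_\delta\to p$ and $e_\delta\to e_0$. For small $\delta$ this pair is therefore a local maximum of $Q$ on $(A-\delta v)\times B$. The set $A-\delta v$ satisfies the outer inequality, so \ref{off} gives
\[
F(r_\delta^{-1}I)=0,\qquad\text{where}\quad0<r_\delta=|y_\delta-\rho_\delta e_\delta|\to0 .
\]
This contradicts \eqref{mono} and proves Claim 3.

\medskip
By Claims 2 and 3 we have $T\not\subseteq\Pi$, and Claim 1 completes the proof.
\end{proof}

\begin{Remark}\label{tubes}
It is not enough that $F$ be nondecreasing. Let $\phi(\tau)=\max\{\tau-\frac12,0\}^2$ and $F=\sum_i\phi(\kappa_i)-(n-1)/4$. This function is symmetric, of class $\mathcal C^1$, and has nonzero gradient on its zero set. Yet the tube of radius one around a large circle satisfies \eqref{W}.
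\end{Remark}

\begin{Remark}\label{lenses}
The theorem fails for general bounded open sets, even of finite perimeter. Suppose $F(I)=0$, and let $S$ be the sphere of radius $2$ about the origin. Cover $\Haus^n$ almost all of $S$ by small disjoint closed caps $D_i$. Let $L_i$ be the open lens bounded by the two small caps of unit spheres that span the rim of $D_i$. It contains the relative interior of $D_i$ and lies in the cone over $D_i$. Hence the lenses are disjoint, and $\Omega=\bigcup_iL_i$ has closure $S\cup\bigcup_i\Clos L_i$.

Away from $S$, the boundary of $\Omega$ is locally a piece of a unit sphere. If $\varphi|\Clos\Omega$ has a local maximum at $x\in S$, then so does $\varphi|S$, and therefore $\II_\varphi(x)\le\frac12I$. No test function has a local minimum on $\R^{n+1}\sim\Omega$ at a point of $S$, since a lens has no interior tangent ball at its rim. So $\Omega$ is a viscosity solution, and none of its components is a ball.
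\end{Remark}

\section{Sobolev hypersurfaces and convex bodies}\label{applications}

A \emph{$W^{2,n}$-domain} is an open set which near each boundary point is the subgraph of a $W^{2,n}$ function. Such functions are continuous, and the principal curvatures are defined almost everywhere from their weak derivatives. For concave functions we use the pointwise second derivatives. The next lemma is a version of the maximum principle of Bony and Lions \cite{Lio}.

\begin{Lemma}\label{bony}
Suppose that near $z\in\partial\Omega$ the set $\Omega$ is the subgraph of $u\in W^{2,n}$, and let $\Haus^n(S)=0$. Let $\mu_1\le\dots\le\mu_n$ be the eigenvalues of $\II_\varphi(z)$.

If $\varphi|\Clos\Omega$ has a local maximum at $z$, there are $x_j\in\partial\Omega\sim S$ with $\liminf_j\kappa_i(x_j)\ge\mu_i$ for all $i$. If $\varphi|\R^{n+1}\sim\Omega$ has a local minimum at $z$, there are $x_j\in\partial\Omega\sim S$ with $\limsup_j\kappa_i(x_j)\le\mu_i$ for all $i$. The second assertion also holds if $u$ is an arbitrary concave function.
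\end{Lemma}

\begin{proof}
Consider the first assertion. By \ref{graphs} and a diagonal argument, we may assume that the level set of $\varphi$ through $z$ is the graph of a $\mathcal C^2$ function $w$, and that $\chi=u-w$ has a strict local maximum at $z'$. For small $\delta>0$ let
\[
E(\chi)=\{x':|x'-z'|\le\delta,\ |\nabla\chi(x')|\le\delta,\ D^2\chi(x')\le0\}.
\]
At its points the curvatures of $\partial\Omega$ are not smaller than those computed from $(\nabla u,D^2w)$, and the latter tend to $\mu$ as $\delta\to0$. So it suffices to show that $E(\chi)$ has positive measure.

Let smooth functions $\chi_l$ converge to $\chi$ uniformly and in $W^{2,n}$, with derivatives converging almost everywhere. Maximizing $\chi_l(x')-q\bullet x'$ for small $q$, we see that $\nabla\chi_l(E(\chi_l))$ contains a fixed ball when $l$ is large. By the area formula and the equi-integrability of $\det D^2\chi_l$, the measures of the sets $E(\chi_l)$ are bounded away from zero. Hence $\limsup_lE(\chi_l)$ has positive measure, and almost all of it lies in $E(\chi)$.

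The second assertion follows in the same way with $\chi=w-u$. If $u$ is concave, this function is semiconvex, and $E(\chi)$ has positive measure by Jensen's lemma \cite[Lemma A.3]{CIL}.
\end{proof}

Thus a $W^{2,n}$-domain that satisfies \eqref{W} almost everywhere is a viscosity solution. Applying \ref{main} to the region enclosed by $\Sigma$, we obtain Theorem \ref{smooth intro}. We also obtain the following result.

\begin{Theorem}\label{sobolev}
Suppose $F$ is balanced and $\Omega$ is a bounded connected $W^{2,n}$-domain such that \eqref{W} holds at $\Haus^n$ almost every point of $\partial\Omega$.

Then $\Omega$ is a ball.
\end{Theorem}

For a convex body $K$, let $\kappa(K,x)$ be the vector of pointwise principal curvatures, defined for $\Haus^n$ a.e.\ $x\in\partial K$. Let $\overline\kappa_K(x,u)\in[0,\infty]^n$ be the vector of generalized principal curvatures, defined for $\Haus^n$ a.e.\ $(x,u)$ in the unit normal bundle $N(K)$. We recall three facts from \cite[2.6]{SchB}; see also \cite[Section 2]{San}. For $\epsilon>0$ the outer parallel body $K_\epsilon$ is of class $\mathcal C^{1,1}$. The map $(x,u)\mapsto x+\epsilon u$ is a bi-Lipschitz map of $N(K)$ onto $\partial K_\epsilon$. The principal curvatures of $\partial K_\epsilon$ are $\overline\kappa_{K,i}/(1+\epsilon\overline\kappa_{K,i})$ almost everywhere. We extend $F$ to infinite arguments by monotone limits.

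\begin{Theorem}\label{convex}
Suppose $F$ is balanced and $K\subseteq\R^{n+1}$ is a convex body such that
\begin{align*}
F(\kappa(K,x))&\ge0\qquad\text{for $\Haus^n$ a.e.\ $x\in\partial K$,}\\
F(\overline\kappa_K(x,u))&\le0\qquad\text{for $\Haus^n$ a.e.\ $(x,u)\in N(K)$.}
\end{align*}

Then $K$ is a ball.
\end{Theorem}

\begin{proof}
By \ref{main} it suffices to show that the interior of $K$ is a viscosity solution. The inner inequality follows from the first hypothesis and \ref{bony}.

Suppose $\varphi|K$ has a local maximum at $z$, and let $\mu$ be the vector of eigenvalues of $\II_\varphi(z)$. By approximation we may assume that $\varphi$ is a polynomial. Let $g$ be the signed distance from its level set through $z$, positive where $\varphi>\varphi(z)$. By convexity, $\nu=\nabla g(z)$ is an outer normal of $K$ at $z$. Fix a small $\epsilon>0$. The nearest point projection onto $K$ maps points close to $z+\epsilon\nu$ to points close to $z$, at which $g\le0$. Hence $g|K_\epsilon$ has a local maximum at $z+\epsilon\nu$. The eigenvalues of $\II_g(z+\epsilon\nu)$ are $\mu_i/(1+\epsilon\mu_i)$.

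Applying \ref{bony} to $K_\epsilon$, we find points $(x_j,u_j)\in N(K)$ at which the second hypothesis holds and such that $\liminf_j\overline\kappa_{K,i}(x_j,u_j)\ge\mu_i$ for every $i$. Therefore $F(\mu)\le0$.
\end{proof}

\begin{Remark}
The second hypothesis has to be imposed on $N(K)$ rather than on $\partial K$. If $F(I)=0$, the body bounded by two unit spherical caps, considered in \cite{San}, satisfies $F(\kappa(K,\cdot))=0$ almost everywhere.
\end{Remark}

We end with a statement about smooth hypersurfaces. It is only qualitative, but it requires no uniform touching ball condition, in contrast with the stability estimates obtained by moving planes in \cite{CRV}.

\begin{Theorem}\label{compactness}
Suppose $F$ is balanced, $\Omega_j$ are bounded $\mathcal C^2$-domains with $\sup_{\partial\Omega_j}|F(\kappa)|\to0$, and $\Omega$ is a bounded connected open set with continuous boundary. Suppose that the closures and the complements of $\Omega_j$ converge in Hausdorff distance to those of $\Omega$, as happens when convex bodies converge to a convex body.

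Then $\Omega$ is a ball.
\end{Theorem}

\begin{proof}
Suppose $\varphi|\Clos\Omega$ has a local maximum at $x$, which we may take to be strict. Then $\varphi|\Clos\Omega_j$ has local maxima at points $x_j\to x$. For large $j$ these points lie on $\partial\Omega_j$, and $\II_\varphi(x_j)$ does not exceed the second fundamental form of $\partial\Omega_j$ at $x_j$. Letting $j\to\infty$ gives $F(\II_\varphi(x))\le0$. The inner inequality is proved in the same way, and \ref{main} applies.
\end{proof}

\end{document}
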